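\documentclass{article}
\usepackage[a4paper, total={6.5in, 9in}]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\wt}{\operatorname{wt}}

\title{A saturation theorem for products and the Submonoid Membership Problem in algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If $G$ is a linear algebraic group over a number field $k$, and $G$ is not virtually solvable, then $G(k)$ has a finitely generated submonoid with undecidable membership problem. For reductive groups this gives a complete classification: Submonoid Membership is decidable in $G(k)$ if and only if $G$ is virtually a torus. The proof combines $p$-adic tests for Diophantine equations with a local-global theorem for products.
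\end{abstract}

\section{Introduction}
Let $D$ be a division algebra of finite dimension over $\Q$. Given $a_1,\ldots,a_r,g\in D$, can we decide whether $g$ is a product of the $a_i$'s? We show that we can exactly when $D$ is commutative.

More generally, the Submonoid Membership Problem for a group $\Gamma$ asks, given a finite set $A\subset\Gamma$ and $g\in\Gamma$, whether $g\in A^*$. Let $G$ be any linear algebraic group over a number field $k$ that is not virtually solvable. Our main result (Theorem~\ref{thm:main}) is that every recursively enumerable subset of $\N$ has the form
$$\{N\in\N\mid g^Nh\in A^*\}$$
for a finite set $A\subset G(k)$ and elements $g,h\in G(k)$. This settles the problem for all reductive groups (Corollary~\ref{cor:reductive}). It also suffices to invert a fixed number of primes, which can be chosen freely from a set of positive density (Corollary~\ref{cor:arithmetic}).

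The classical proofs of undecidability start from a direct product of free monoids or free groups, or from unipotent matrices. A non-solvable algebraic group need not contain any of these. For example, if $D$ is a central division algebra of prime degree over $k$, then $\SL_1(D)$ has no nontrivial unipotent elements, its noncentral elements have abelian centralizers, and its solvable subgroups are virtually abelian. We therefore choose the basic elements only by congruence conditions, and use a compactness argument to produce the relations that we need.

\subsection{A saturation theorem}
Suppose that a rational point $g$ is a product of $M$ elements of a fixed finite set, and that at finitely many primes we are given another factorization of $g$ into $M$ bounded $p$-adic factors. For the minimal non-solvable groups, we show that this local factorization can be approximated by a rational one, with factors from a finite set that does not depend on $g$ or $M$ (Theorem~\ref{thm:sat}). This turns $p$-adic conditions on a word into an exact equation in a finitely generated monoid.

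\subsection{Related results}
Shafrir \cite{shafrir} proved a saturation theorem for submonoids of nilpotent groups and used it to solve their Identity Problem. Bodart and Dong \cite{bd} solved the Identity Problem in all virtually solvable matrix groups over the algebraic numbers. Submonoid Membership is harder: Roman'kov \cite{romankov} showed it to be undecidable in a nilpotent group. It is decidable for commuting matrices \cite{bbcil}.

On the non-solvable side, Mihailova's construction \cite{mihailova} gives undecidability in every group containing $F_2\times F_2$. Bell and Potapov \cite{bp} proved undecidability for $2\times2$ quaternion matrices and for rotations of the $3$-sphere. Membership is decidable for nonsingular $2\times2$ integer matrices \cite{ps} and for certain flat rational subsets of $\mathrm{GL}_2(\Q)$ \cite{dps}. When singular generators are allowed, Quartz, Shevchenko, De Sterck and Liu \cite{qsdl} recently showed that mortality is undecidable for $2\times2$ integer matrices.

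We use several known ideas. B\"uchi and Senger \cite{bs} defined multiplication from word equations and letter counts. Recording the states of an automaton in the generators of a submonoid is a standard device, see for example \cite{ls}. It usually needs a free factor, and we replace that by a comparison of $p$-adic norms. The proof of Theorem~\ref{thm:sat} is a version of the \v{S}varc--Milnor argument, and its use of an extra place to avoid the cusp is in the spirit of \cite{lmr}.

We do not classify the solvable groups. We also do not settle the Identity Problem in non-solvable groups, because our proof uses the target to ensure that certain generators occur only once.

\section{Notations}\label{sec:notations}
We let $\N=\{0,1,\ldots\}$ and abbreviate ``recursively enumerable'' to r.e. For a subset $A$ of a group, $A^M$ is the set of products of $M$ elements of $A$, and $A^*=\bigcup_{M\ge0}A^M$. For a word $u$, its length is $|u|$ and the number of occurrences of a letter $x$ is $|u|_x$.

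For a matrix or vector over $\Q_p$, the norm $\|\cdot\|$ is the largest absolute value of an entry. A vector is \emph{primitive} if its norm is $1$. The standard column vectors are $e_1,\ldots,e_n$, where $n\ge2$. We write $U=U_p$ for the kernel of $\SL_n(\Z_p)\to\SL_n(\F_p)$, and put
$$\alpha=\diag(p^{1-n},p,\ldots,p),\qquad \beta=\diag(p^{-1},1,\ldots,1,p),\qquad Z=(e_1+e_n)(e_1-e_n)^t .$$
Note that $Z^2=0$. The prime to which $U,\alpha,\beta$ refer will be clear from the context.

An algebraic group $G$ is \emph{virtually solvable} if its identity component $G^\circ$ is solvable. Let $H$ be a simply connected, absolutely almost simple group over a number field $K$, with ring of adeles $\Ad$. Then $H(K)$ is discrete in $H(\Ad)$. We use the following results from \cite[Chapters 5--7]{pr}.
\begin{enumerate}
\item[(F1)] \emph{Weak approximation.} $H(K)$ is dense in $\prod_{v\in S}H(K_v)$ for every finite set $S$ of places.
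\item[(F2)] If $H$ is $K$-anisotropic, then $H(K)$ has no nontrivial unipotent element and $H(K)\backslash H(\Ad)$ is compact.
\item[(F3)] If $K$ is totally imaginary and $H$ is not of type $\mathsf A$, then $H$ is $K$-isotropic.
\item[(F4)] \emph{Strong approximation.} If $H(K_v)$ is not compact, then $H(K)H(K_v)$ is dense in $H(\Ad)$.
\end{enumerate}

\section{Minimal non-solvable groups}\label{sec:minimal}
Call a simply connected, absolutely almost simple group $H$ over a number field $K$ \emph{minimal} if:
\begin{itemize}
\item $H$ is of type $\mathsf A$;
\item every proper algebraic $K$-subgroup of $H$ is virtually solvable;
\item either $H$ is $K$-anisotropic, or $K=\Q$ and $H=\SL_2$.
\end{itemize}

\begin{Proposition}\label{prop:minimal}
Let $G$ be a linear algebraic group over a number field $k$ that is not virtually solvable. There are a minimal group $H$ over a number field $K$ and a homomorphism $\varphi:H(K)\to G(k)$ whose kernel lies in the center of $H$. It is induced by a $\Q$-morphism $R_{K/\Q}H\to R_{k/\Q}G$.
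\end{Proposition}
\begin{proof}
Choose a connected non-solvable $\Q$-subgroup $G_0$ of $R_{k/\Q}G$ of least dimension. By the Levi decomposition, $G_0$ is semisimple and almost $\Q$-simple. Its simply connected cover is therefore $R_{K/\Q}H$ with $H$ simply connected and absolutely almost simple. This gives $\varphi$. A proper $K$-subgroup of $H$ that is not virtually solvable would give a smaller choice of $G_0$.

If $H$ is isotropic, the Lie algebra of $G_0$ has a nonzero rational nilpotent element. The Jacobson--Morozov theorem gives a nontrivial $\Q$-morphism $\SL_2\to G_0$, which is onto by the choice of $G_0$. Hence $K=\Q$ and $H=\SL_2$.

Finally, suppose that $H$ is anisotropic and not of type $\mathsf A$. Let $K'$ be a totally imaginary quadratic extension of $K$. By (F3), $H$ has a proper parabolic $K'$-subgroup $P$. We may assume that $P$ is not a Borel subgroup, since a quasi-split group that is not of type $\mathsf A$ has relative rank at least $2$. Let $P'$ be the Galois conjugate of $P$. Then $P\cap P'$ is a proper $K$-subgroup, and
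$$\dim(P\cap P')\ge 2\dim P-\dim H>\operatorname{rank}H,$$
because the middle term is the dimension of a Levi subgroup of $P$. The unipotent radical of $P\cap P'$ is trivial by (F2). So $(P\cap P')^\circ$ is reductive and too large to be a torus. It is therefore not solvable, a contradiction.
\end{proof}

From now on $H$ is a minimal group over $K$. Fix a finite extension $L/K$ and an isomorphism $H_L\cong\SL_n$, so that $H(K)\subset\SL_n(L)$. For $H=\SL_2$ we take $L=\Q$ and the identity map. Call a prime $p$ \emph{good} if $p>\max(n,3)$ and $p$ splits completely in $L$. The good primes have positive density. For each of them fix an embedding $L\to\Q_p$. It defines a place of $K$, also denoted by $p$, with $H(K_p)=\SL_n(\Q_p)$. For a finite set $S$ of good primes, put
$$H_S=\prod_{p\in S}\SL_n(\Q_p).$$
By (F1), we can choose an element of $H(K)$ subject to any nonempty open conditions at finitely many good primes.

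\section{A saturation theorem for products}
\begin{Theorem}\label{thm:sat}
Let $S$ be a finite set of good primes, $\Omega\le H_S$ a compact open subgroup, $C\subset H_S$ a compact set, and $A\subset H(K)$ a finite set. There is a finite set $B\subset H(K)$ with the following property. If $M\ge1$, $g\in A^M$, and $g=c_1\cdots c_M$ in $H_S$ with $c_i\in C$, then
$$g=b_1\cdots b_M\quad\text{for some } b_i\in B \text{ whose image in } H_S \text{ lies in } \Omega c_i\Omega .$$
\end{Theorem}
\begin{proof}
All compact sets and constants below are independent of $g$, $M$ and the factorizations. Write $g=a_1\cdots a_M$ with $a_i\in A$. Let $g_i\in H(\Ad)$ be equal to $c_1\cdots c_i$ at $S$ and to $a_1\cdots a_i$ at all other places. Then $g_0=1$, $g_M=g$, and the steps $g_{i-1}^{-1}g_i$ lie in a compact set.

We claim that there are compact sets $D_1,D_2\subset H(\Ad)$ and adeles $g_i'$, equal to $g_i$ at $S$, such that
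\begin{equation}\label{eq:path}
g_0'=1,\qquad g_M'=g,\qquad (g_{i-1}')^{-1}g_i'\in D_1,\qquad g_i'\in H(K)D_2 .
\end{equation}
If $H$ is anisotropic, take $g'_i=g_i$ and use (F2).

Suppose $H=\SL_2$ and $K=\Q$. For a line $\ell=\Q\xi$ of rational row vectors and $y\in H(\Ad)$, define the height of $\ell$ at $y$ to be $\prod_v\|\xi y_v\|_v$, with the Euclidean norm at the real place. Taking determinants and using the product formula, the heights of two distinct lines have product at least $1$. By Mahler's criterion, the adeles at which all heights are at least a given $\varepsilon>0$ lie in $H(\Q)D_2$ for a compact set $D_2$.

Choose $Q>1$ so that each step changes each height by a factor between $1/Q$ and $Q$. Call $i$ \emph{low} if some line $\ell_i$ has height $\delta_i<1/Q$ at $g_i$. This line is unique. The indices $0$ and $M$ are not low. If $i$ and $i+1$ are both low, then $\ell_{i+1}$ has height less than $1$ at $g_i$, so $\ell_{i+1}=\ell_i$.

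Fix a good prime $x\notin S$ with $A\subset\SL_2(\Z_x)$. For each line $\ell$, fix $\kappa_\ell\in\SL_2(\Z)$ whose first row spans $\ell$. If $i$ is not low, put $k_i=0$ and $g_i'=g_i$. If $i$ is low, let $k_i$ be least with $x^{k_i}\delta_i\ge1/Q$, and obtain $g_i'$ from $g_i$ by replacing its component at $x$ with
$$\kappa_{\ell_i}^{-1}\diag(x^{-k_i},x^{k_i})\,\kappa_{\ell_i}.$$
The height of $\ell_i$ at $g_i'$ lies in $[1/Q,x/Q)$, so all other heights there are at least $Q/x$. Moreover $|k_{i+1}-k_i|\le1+\log_xQ$ for all $i$. Since consecutive low indices have the same line, the new steps at $x$ are bounded. This proves \eqref{eq:path}.

Let $W\le H(\Ad)$ be the open subgroup of adeles whose component at $S$ lies in $\Omega$. By (F1), $H(\Ad)=H(K)W$. Finitely many cosets of $W$ cover $D_2$, so $D_2\subset H(K)D_3$ for a compact set $D_3\subset W$ containing $1$. Write $g_i'=\gamma_id_i$ with $\gamma_i\in H(K)$, $d_i\in D_3$ and $d_0=d_M=1$. The elements
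$$b_i=\gamma_{i-1}^{-1}\gamma_i=d_{i-1}(g_{i-1}')^{-1}g_i'd_i^{-1}$$
have product $g$ and lie in $\Omega c_i\Omega$ at $S$. They belong to $B=H(K)\cap D_3D_1D_3^{-1}$, which is finite because $H(K)$ is discrete.
\end{proof}

\section{Products of $p$-adic matrices}
In this section $p$ is a good prime. Call $J\in\SL_n(\Q_p)$ a \emph{corner matrix} if its entries $J_{11},J_{1n},J_{n1},J_{nn}$ all have absolute value $\|J\|$. The corner matrices of a given norm form an open set. Put $\nu=n^2-1$. Call $\tau_1,\ldots,\tau_\nu\in U$ a \emph{basis} of $U$ if the matrices $(\tau_i-1)/p$ reduce to a basis of $\mathfrak{sl}_n(\F_p)$. This is a nonempty open condition. We begin with three standard computations.

\begin{Proposition}\label{prop:local}
\begin{enumerate}
\item[(a)] If $t\in\{\alpha^{\pm1},\beta^{\pm1}\}$ and $i,j\ge0$, then $(Ut^iU)(Ut^jU)=Ut^{i+j}U$.
\item[(b)] Consider a product in which corner matrices alternate with elements of sets $U\beta^cU$, where $c\in\Z\setminus\{0\}$ may vary. Its norm is the product of the norms of its factors.
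\item[(c)] If $P$ is a finite set of good primes and $\tau_1,\ldots,\tau_\nu\in H(K)$ is a basis of $U_p$ for all $p\in P$, then the products $\tau_1^{k_1}\cdots\tau_\nu^{k_\nu}$ with $k_i\in\N$ are dense in $\prod_{p\in P}U_p$.
\end{enumerate}
\end{Proposition}
\begin{proof}
(a) Every $\kappa\in U$ is a product of a lower and an upper triangular element of $U$, in either order. The absolute values of the diagonal entries of $t$ are monotone. For one of the two orders, we therefore have $\kappa=\kappa_1\kappa_2$ with $t^i\kappa_1t^{-i}\in U$ and $t^{-j}\kappa_2t^j\in U$.

(b) Multiply each factor by a power of $p$ to make its norm $1$, and reduce modulo $p$. An element of $U\beta^cU$ has norm $p^{|c|}$, and it reduces to $e_1e_1^t$ if $c>0$ and to $e_ne_n^t$ if $c<0$. A corner matrix reduces to a matrix with four nonzero corner entries. So the product of the reductions is nonzero.

(c) Let $U^{(j)}$ be the kernel of reduction modulo $p^j$. The group $U^{(j)}/U^{(j+1)}\cong\mathfrak{sl}_n(\F_p)$ is central in $U/U^{(j+1)}$. Since $p$ is odd, the elements $\tau_i^{p^{j-1}}$ form a basis of it. By induction on $j$, the products cover $U/U^{(j)}$. In this quotient the exponents matter only modulo a power of $p$, so the Chinese remainder theorem handles all $p\in P$ at once.
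\end{proof}

The next proposition lets one congruence test three conditions. Fix $\sigma_1,\sigma_2,\sigma_3\in\SL_n(\Z)$ such that $\sigma_1=1$, the first row of $\sigma_2$ is $e_2^t$, and the first row of $\sigma_3$ is $e_3^t$ if $n\ge3$ and $e_1^t+e_2^t$ if $n=2$.

\begin{Proposition}\label{prop:three}
Let $m\in\N$. For $j=1,2,3$ let $X_j\in U$ and $Y_j\in\sigma_j^{-1}U\alpha^{-m}X_j\alpha^mU\sigma_j$.
\begin{enumerate}
\item[(a)] If $X_je_1\in\Z_pe_1+p^{nm+1}\Z_p^n$ for all $j$, then $Y_1Y_2Y_3\in U$.
\item[(b)] If $Y_1Y_2Y_3\in U$, then $X_je_1\in\Z_pe_1+p^{nm}\Z_p^n$ for all $j$.
\end{enumerate}
\end{Proposition}
\begin{proof}
The vector $X_je_1$ is a unit multiple of $e_1+w_j$, where $w_j\in p\Z_p^n$ has first coordinate $0$. Then $X_j=(1+w_je_1^t)X_j'$, where $X_j'\in U$ preserves the line of $e_1$. Conjugation by $\alpha^{-m}$ keeps $X_j'$ in $U$, so
$$\alpha^{-m}X_j\alpha^m\in(1+p^{-nm}w_je_1^t)\,U.$$
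Since $U$ is normal in $\SL_n(\Z_p)$, this gives (a).

For (b), move all factors from $U$ to the right by conjugation. We get $T_1T_2T_3\in U$ with $T_j=1+v_jf_j$. Here $f_j$ is an integral row vector congruent modulo $p$ to the first row of $\sigma_j$, and $v_j$ is a column vector with $f_jv_j=0$ and $\|v_j\|=\|p^{-nm}w_j\|$. We must show that each $v_j$ is integral.

If $n\ge3$, the $f_j$ are independent modulo $p$. Take an integral $\xi$ with $f_1\xi=1$ and $f_2\xi=f_3\xi=0$. Then $T_1T_2T_3\xi=\xi+v_1$, so $v_1$ is integral.

If $n=2$, take an integral $\xi$ with $f_1\xi=1$ and $f_2\xi=0$, so that $f_3\xi\equiv1\pmod p$. We have $T_1T_2=\kappa T_3^{-1}$ with $\kappa\in U$, and hence
$$\xi+v_1=\kappa\xi-(f_3\xi)\,\kappa v_3 .$$
Suppose $\|v_1\|=p^e>1$. Then $p^ev_1$ is primitive and congruent to $-p^ev_3$ modulo $p$. Its reduction is killed by both $f_1$ and $f_3$, which are independent modulo $p$. This is impossible, so again $v_1$ is integral.

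In both cases $T_2T_3$ is now integral. Applying it to an integral vector $\xi$ with $f_2\xi=1$ and $f_3\xi=0$ shows that $v_2$ is integral. Then $T_3$ is integral, and so is $v_3$.
\end{proof}

We will use the three conditions to say that two words nearly share an eigenvector. With enough precision, this forces them to commute.

\begin{Proposition}\label{prop:gap}
Let $a,b\in H(K)$ be $p$-integral and freely generate a free group. There is a positive integer $c$ with the following property. If $y,z$ are positive words in $a,b$, $m\ge c(|y|+|z|)$, and a primitive vector $\xi\in\Z_p^n$ satisfies
$$y\xi,\ z\xi\in\Z_p\xi+p^m\Z_p^n,$$
then $yz=zy$.
\end{Proposition}
\begin{proof}
Suppose $yz\ne zy$, and put $t=|y|+|z|$. The group $\langle y,z\rangle$ is free and not abelian, so it is Zariski dense in $H$ by minimality. Hence $y,z$ generate the algebra $M_n(L)$. The spans of their products of length at most $i$ increase strictly until they stabilize. So $M_n(L)$ has a basis consisting of products of fewer than $n^2$ factors from $\{y,z\}$. Let $\Delta\in L^\times$ be the determinant of this basis with respect to the matrix units.

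Take a primitive row vector $f$ with $f\xi=0$. The linear form $X\mapsto fX\xi$ is primitive, and it vanishes modulo $p^m$ on our basis, which is $p$-integral. Therefore $\Delta\in p^m\Z_p$.

Choose a positive integer $d$ such that the entries of $da$ and $db$ are algebraic integers. Then $d^{n^4t}\Delta$ is a nonzero algebraic integer. All its conjugates have absolute value at most $c_0^t$, where $c_0$ depends only on $a,b,d$. Its norm to $\Q$ is a nonzero integer divisible by $p^m$, so $p^m\le c_0^{t[L:\Q]}$. Any $c>[L:\Q]\log_pc_0$ gives a contradiction.
\end{proof}

\section{Diophantine equations and regular languages}
We now encode an r.e.\ set by $p$-adic conditions on the words of a regular language. We keep the freedom to prescribe the letters at other primes, which the next section needs.

\begin{Proposition}\label{prop:encode}
Let $E\subset\N$ be r.e. There are a finite alphabet $\Sigma$, a letter $o\in\Sigma$, and a regular language $\mathcal L$ of nonempty words over $\Sigma$, with the following property.

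Let $R$ be a finite set of good primes and $O\subset H_R$ a nonempty open set. Then there are a finite set $P$ of good primes disjoint from $R$, a compact open subgroup $\Omega\le H_P$, and a homomorphism $\pi:\Sigma^*\to H(K)$ with $\pi(\Sigma)\subset O$, such that
$$N\in E\iff\pi(o^Nu)\in\Omega\ \text{ for some }u\in\mathcal L .$$
\end{Proposition}
\begin{proof}
By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{mat}, $E$ is Diophantine. So there is a finite system of homogeneous linear equations and \emph{products} $vv'=v''$ such that $N\in E$ if and only if the system has a solution in $\N$ with $v_0=N$ and $v_1=1$.

\medskip
\emph{Step 1: the language.} For each product take new letters $a,b,d,d',\tau_1,\ldots,\tau_\nu,\tau'_1,\ldots,\tau'_\nu$, and three consecutive \emph{segments}. The words allowed in these three segments are
$$d^*\,\tau_1^*\cdots\tau_\nu^*\ W_j\ (\tau_1')^*\cdots(\tau_\nu')^*\,(d')^*,\qquad W_1=\{\varepsilon\},\quad W_2=a^*b,\quad W_3=\{a,b\}^* .$$
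Number all the segments $1,\ldots,s$. For each letter $x$ introduced so far and each segment $i$, add a variable $[x,i]$ to the system.

For each variable $v$, old or new, take two letters $\lambda_v,\rho_v$. Finally take letters $o$, $t_0,\ldots,t_s$ and $\theta_1,\ldots,\theta_\nu$. The language $\mathcal L$ consists of the words
$$u=u_L\ t_0\eta_0\ u_1\ t_1\eta_1\ \cdots\ u_s\ t_s\eta_s\ u_R .$$
Here $u_i$ is allowed in segment $i$, each $\eta_j$ is a word in the $\theta$'s, $u_R$ is a word in the $\rho$'s, and $u_L$ is a word in the $\lambda$'s that contains $\lambda_{v_1}$ exactly once.

\medskip
\emph{Step 2: linear equations on letter counts.} Form a linear system $\mathcal S$ by keeping the original linear equations and replacing each product $vv'=v''$, with segments $i,i+1,i+2$, by
\begin{gather*}
[x,i]=[x,i+1]=[x,i+2]\qquad\text{for its letters }x\ne a,b,\\
[a,i+1]=v,\qquad[b,i+2]=v',\qquad[a,i+2]=v'',\\
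[d,i]=[d',i]=c\,(v_1+v+v'+v'').
\end{gather*}
The positive integer $c$ will be fixed in Step 3.

A \emph{balance at $t_j$} is given by a weight function $\wt:\Sigma\to\N$ that vanishes on the $t$'s and $\theta$'s. It holds for the word $o^Nu$ if the total weights to the left and to the right of $t_j$ are equal. We impose the following balances.
\begin{enumerate}
\item[(B1)] At $t_0$: $|u_L|_{\lambda_v}=|u_R|_{\rho_v}$ for each variable $v$. We call this number the \emph{value} of $v$.
\item[(B2)] At $t_0$: $N=|u_R|_{\rho_{v_0}}$.
\item[(B3)] At $t_0$: each equation of $\mathcal S$, written with nonnegative coefficients on both sides. Its left side is counted in $u_L$ and its right side in $u_R$.
\item[(B4)] At $t_j$, for $0\le j\le s$ and each segment letter $x$:
$$\sum_{i>j}|u_L|_{\lambda_{[x,i]}}+\sum_{i\le j}|u_i|_x=\sum_{i>j}|u_i|_x+\sum_{i\le j}|u_R|_{\rho_{[x,i]}} .$$
\end{enumerate}
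Assume (B1), and let $\delta_i$ be $|u_i|_x$ minus the value of $[x,i]$. Then (B4) says that $\sum_{i\le j}\delta_i=\sum_{i>j}\delta_i$ for all $j$, which means that all $\delta_i$ vanish. So, given (B1), the other balances hold exactly when $v_0$ has value $N$, each $[x,i]$ has value $|u_i|_x$, and the values solve $\mathcal S$.

\medskip
\emph{Step 3: the matrices.} Let $P$ consist of distinct good primes outside $R$, one for each balance and one for each product. Fix a signed permutation matrix $\omega\in\SL_n(\Z)$ with $\omega\beta\omega^{-1}=\beta^{-1}$. Besides $\pi(\Sigma)\subset O$, we require the following.
\begin{itemize}
\item At the prime $q$ of a balance at $t_j$: $\pi(t_j)\in\omega U$, and $\pi(x)\in\beta^{\wt(x)}U$ for all other letters $x$. Put $\Omega_q=\SL_n(\Z_q)$.
\item At the prime $p$ of a product with segments $i,i+1,i+2$, using the letters of that product:
$$\pi(d)\in\alpha^{-1}U,\quad\pi(d')\in\alpha U,\quad\pi(t_i)\in\sigma_2^{-1}U,\quad\pi(t_{i+1})\in\sigma_2\sigma_3^{-1}U,\quad\pi(t_{i+2})\in\sigma_3U.$$
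All other letters of $\Sigma$ map into $U$. The $\tau$'s map to a basis of $U$, and so do the $\tau'$'s. Modulo $p^2$,
$$\pi(a)\equiv1,\qquad\pi(b)\equiv1+p\diag(n-1,-1,\ldots,-1).$$
Put $\Omega_p=U$.
\item At every prime of $P$, the $\theta$'s map to a basis of $U$.
\item At one further good prime, $\pi(a)\in\beta U$ and $\pi(b)\in J\beta UJ^{-1}$ for each product, where $J=1+2Z$.
\end{itemize}
Let $\Omega=\prod_{p\in P}\Omega_p$. The conditions on each letter are open and can be met by (F1). Both $J$ and $J^{-1}$ are corner matrices of norm $1$. By Proposition~\ref{prop:local}(a),(b), every nontrivial reduced word in $\pi(a),\pi(b)$ has norm greater than $1$ at the last prime. So each pair $\pi(a),\pi(b)$ freely generates a free group.

The constant $c$ affects only the weights of the $\lambda$'s and $\rho$'s. We can therefore choose the primes and the elements $\pi(a),\pi(b)$ first. We then take $c$ so that Proposition~\ref{prop:gap} applies to every product at its prime, and finally choose the other letters.

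\medskip
\emph{Step 4: if $\pi(o^Nu)\in\Omega$, then $N\in E$.} Consider a balance, with total weights $M$ and $M'$ on the two sides. At its prime $q$, Proposition~\ref{prop:local}(a) gives $\pi(o^Nu)=g_1\omega g_2$ with $g_1\in U\beta^MU$ and $g_2\in U\beta^{M'}U$. This product lies in $\SL_n(\Z_q)$, so $\|g_1^{-1}\|=\|g_2\|$, that is, $M=M'$. Hence all balances hold.

Now consider a product $vv'=v''$, with prime $p$. We identify variables with their values. By the equations of $\mathcal S$, its three segments are
$$d^mFw_jF'(d')^m,\qquad w_1=\varepsilon,\quad w_2=y=a^vb,\quad w_3=z .$$
The words $F$ in the $\tau$'s and $F'$ in the $\tau'$'s are the same in all three. Also $|z|_b=v'$, $|z|_a=v''$ and $m=c(|y|+|z|)$. At $p$, write
$$\pi(d)^m=\kappa_1\alpha^{-m}\kappa_2,\qquad\pi(d')^m=\kappa_3\alpha^m\kappa_4,\qquad\kappa_1,\ldots,\kappa_4\in U,$$
and put
\begin{equation}\label{eq:X}
\Phi=\kappa_2\pi(F),\qquad\Phi'=\pi(F')\kappa_3,\qquad X_j=\Phi\,\pi(w_j)\,\Phi' .
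\end{equation}
Since $U$ is normal in $\SL_n(\Z_p)$, the element $\pi(o^Nu)$ has the form $Y_1Y_2Y_3$ of Proposition~\ref{prop:three}. So each $X_je_1$ is a unit multiple of $e_1$ modulo $p^m$. Comparing $j=2,3$ with $j=1$, the vector $\xi=\Phi'e_1$ is an eigenvector of both $\pi(y)$ and $\pi(z)$ modulo $p^m$.

By Proposition~\ref{prop:gap}, $y$ and $z$ commute in the free group. The word $y$ is not a proper power, so $z$ is a power of $y$. Counting $b$'s gives $z=y^{v'}$, and counting $a$'s gives $v''=vv'$. The values thus solve the original system, and $N\in E$.

\medskip
\emph{Step 5: if $N\in E$, then $\pi(o^Nu)\in\Omega$ for some $u\in\mathcal L$.} Take a solution of the original system. For each product put $y=a^vb$, $z=y^{v'}$ and $m=c(|y|+|z|)$. At its prime $p$, the matrix $(\pi(y)-1)/p$ reduces to $\diag(n-1,-1,\ldots,-1)$. The eigenvalue $n-1$ is simple because $p\nmid n$. By Hensel's lemma, $\pi(y)$ has an eigenvector congruent to $e_1$ modulo $p$. After scaling, it equals $\Psi e_1$ for some $\Psi\in U$. It is also an eigenvector of $\pi(z)$.

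By Proposition~\ref{prop:local}(c), we can choose $F,F'$ so that $\Phi\equiv\Psi^{-1}$ and $\Phi'\equiv\Psi$ modulo $p^{nm+1}$ in \eqref{eq:X}. This fixes the three segments. By Proposition~\ref{prop:three}(a), $\pi(o^Nu)\in\Omega_p$, whatever the rest of $u$ is. After doing this for every product, choose $u_L$ and $u_R$ to record the solution and the letter counts. All balances now hold.

It remains to choose $\eta_0,\ldots,\eta_s$. Let $q$ be the prime of a balance at $t_j$. Consider the tuples $(\epsilon_0,\ldots,\epsilon_s)\in U_q^{s+1}$ which, substituted for the $\pi(\eta_i)$, put the whole product in $\Omega_q$. They form an open set. To see that it is nonempty, take $\epsilon_i=1$ for $i\ne j$. The product then has the form
$$\kappa_1\beta^M\kappa_2\,\pi(t_j)\,\epsilon_j\,\kappa_3\beta^M\kappa_4,\qquad\kappa_1,\ldots,\kappa_4\in U_q .$$
Choose $\epsilon_j\in U_q$ with $\kappa_2\pi(t_j)\epsilon_j\kappa_3=\omega$, and use $\beta^M\omega\beta^M=\omega$. By Proposition~\ref{prop:local}(c), some words $\eta_0,\ldots,\eta_s$ meet these open conditions at all such $q$ simultaneously.
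\end{proof}

\section{The Submonoid Membership Problem for algebraic groups}
Two features of Proposition~\ref{prop:encode} must be removed. Theorem~\ref{thm:sat} will replace the open subgroup $\Omega$ by finitely many generators. The regular language is harder, since the generators of a submonoid can be multiplied in any order. We cut a relation into three arcs, and use norms to show that each arc breaks the rules of the automaton as often as the other two together. This is possible only if no rule is broken.

\begin{Theorem}\label{thm:main}
Let $G$ be a linear algebraic group over a number field $k$, and assume that $G$ is not virtually solvable. For every r.e.\ set $E\subset\N$ there are a finite set $A\subset G(k)$ and elements $g,h\in G(k)$ such that
$$E=\{N\in\N\mid g^Nh\in A^*\}.$$
In particular, $G(k)$ has a fixed finitely generated submonoid with undecidable membership problem.
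\end{Theorem}
\begin{proof}
Take $H$ and $\varphi$ from Proposition~\ref{prop:minimal}. We construct $A,g,h$ in $H(K)$ so that $N\in E$ implies $g^Nh\in A^*$, while $\zeta g^Nh\in A^*$ for a central element $\zeta$ implies $N\in E$. Their images under $\varphi$ then prove the theorem.

\medskip
\emph{Step 1: types and markers.} Apply Proposition~\ref{prop:encode} to the set $E+1$. Take a nondeterministic automaton for $\mathcal L$, without empty transitions, with one initial state $q_0$ and one final state $q_1$. Its states have \emph{type $1$}. Add a state $q_2$ of type $2$ and a state $q_3$ of type $3$. Identify the states with the integers $1,\ldots,l$.

Let $R$ consist of seven good primes $r_0,r_1,r_1',r_2,r_2',r_3,r_3'$, all greater than $2l+1$. Let $U'$ be the kernel of reduction modulo $r_0^{11}$ in $\SL_n(\Z_{r_0})$. For $i,j\in\{1,2,3\}$, put $c_{ij}=-2$ if $i=j$ and $c_{ij}=1$ otherwise. Define the compact open set $O_j\subset H_R$ to be
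$$U'\ \text{ at }r_0,\qquad U\beta^{c_{ij}}U\ \text{ at }r_i\text{ and at }r_i'\quad(i=1,2,3).$$
Proposition~\ref{prop:encode} with $O=O_1$ gives $P$, $\Omega$ and $\pi$.

For each state $q$, choose a \emph{marker} $\mu_q\in H(K)$ by (F1), as follows.
\begin{itemize}
\item At $r_0$, it lies in $U'$, $U'\beta^2$ or $U'\beta^5$, according as $q$ has type $1$, $2$ or $3$.
\item At $r_i$ it is close to $1+2qZ$, and at $r_i'$ it is close to $1+qZ/r_i'$, for $i=1,2,3$.
\end{itemize}
Since $Z^2=0$ and the primes exceed $2l+1$, close enough approximations ensure that for $q\ne q'$,
\begin{equation}\label{eq:break}
\mu_q\mu_{q'}^{-1}\text{ is a corner matrix of norm }1\text{ at }r_i,\text{ and of norm }r_i'\text{ at }r_i' .
\end{equation}

\medskip
\emph{Step 2: the generators.} Put $S=P\cup R$ and $C_j=\Omega\times O_j\subset H_S$. These sets are invariant on both sides under the compact open subgroup
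$$\Omega'=\Omega\times U'\times\prod_{r\in R\setminus\{r_0\}}U_r .$$
Apply Theorem~\ref{thm:sat} to $\Omega'$, the compact set $C_2\cup C_3$ and the finite set $\pi(\Sigma)^{-1}\cup\{1\}$. Let $B$ be the resulting set, and let $B_j$ consist of its elements that lie in $C_j$.

Relabel each transition of the automaton by the image of its letter under $\pi$. Add transitions $q_1\to q_2$ and $q_2\to q_2$ with every label in $B_2$. Add transitions $q_2\to q_3$ and $q_3\to q_3$ with every label in $B_3$. The \emph{type} of a transition is the type of its target, so labels of type $j$ lie in $O_j$. A transition is \emph{special} if its source and target have different types. Define
$$A=\{\mu_q^{-1}\,x\,\mu_{q'}\mid q\xrightarrow{\;x\;}q'\text{ is a transition}\},\qquad g=\mu_{q_0}^{-1}\pi(o)^{-1}\mu_{q_0},\qquad h=\mu_{q_0}^{-1}\pi(o)^{-1}\mu_{q_3}.$$
Then $g^Nh=\mu_{q_0}^{-1}\pi(o)^{-N-1}\mu_{q_3}$.

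\medskip
\emph{Step 3: if $N\in E$, then $g^Nh\in A^*$.} Take $u\in\mathcal L$ with $\pi(o^{N+1}u)\in\Omega$. Put $M=N+1+|u|$ and $\gamma=\pi(o^{N+1}u)^{-1}$. We claim that $\gamma\in C_2^MC_3^M$ in $H_S$. At $P$ and $r_0$ this holds because $\gamma$ lies in the group $\Omega\times U'$. At $r_i$ and $r_i'$, since $c_{i1}+c_{i2}+c_{i3}=0$, we have
$$\gamma\in U\beta^{-Mc_{i1}}U=U\,(\beta^{c_{i2}})^M(\beta^{c_{i3}})^M\,U .$$
By Theorem~\ref{thm:sat}, $\gamma\in B_2^MB_3^M$. So there is a path from $q_0$ to $q_3$ whose labels multiply to $\pi(u)\gamma=\pi(o)^{-N-1}$. The product of the corresponding generators is $g^Nh$.

\medskip
\emph{Step 4: each kind of special transition occurs once.} For the converse, suppose that the generators of transitions $f_1,\ldots,f_m$ have product $\zeta g^Nh$, where $\zeta$ is central. Thus $\zeta$ is a scalar with $\zeta^n=1$.

At $r_0$ we have $\beta^{-e}U'\beta^e\subset U$ for $0\le e\le5$. So the generators of nonspecial transitions lie in $U$, those of transitions $q_1\to q_2$ lie in $U\beta^2U$, and those of transitions $q_2\to q_3$ lie in $U\beta^3U$. Also $g^Nh\in U\beta^5U$. If the two special kinds occur $x$ and $y$ times, Proposition~\ref{prop:local}(a) and a comparison of norms give $2x+3y=5$. Hence $x=y=1$. Comparing the upper left entries gives $\zeta\equiv1\pmod{r_0}$. Since $r_0\nmid n$, we get $\zeta=1$.

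\medskip
\emph{Step 5: the transitions form a path.} Add a formal transition $f_0$ from $q_3$ to $q_0$ with label $\pi(o)^{N+1}$. It is special and has type $1$. Let $x_t$ be the label of $f_t$. With indices modulo $m+1$, put $J_t=\mu_q\mu_{q'}^{-1}$, where $q$ is the target of $f_t$ and $q'$ is the source of $f_{t+1}$. Our equation becomes the cyclic relation
\begin{equation}\label{eq:cycle}
x_0J_0\,x_1J_1\cdots x_mJ_m=1 .
\end{equation}
If $q=q'$ then $J_t=1$. Otherwise we call $J_t$ a \emph{break}.

There is exactly one special transition of each type. Cutting the cycle just before their labels divides it into three arcs. Fix $i\in\{1,2,3\}$, and make only the cuts before the special labels of types $i$ and $i+1$, taken modulo $3$. This gives two parts $X,Y$ with $XY=1$.

At $r_i$ and $r_i'$, every label lies in a set $U\beta^cU$, with the same $c$ at both primes. We have $c<0$ for type $i$, and $c>0$ for the other two types. In the absence of a break, the type changes only at a special label, and then it increases by $1$ modulo $3$. So within $X$ or $Y$, consecutive labels with no break between them have exponents of the same sign. By Proposition~\ref{prop:local}(a) we can merge them. By \eqref{eq:break}, both $X$ and $Y^{-1}$ are then alternating products as in Proposition~\ref{prop:local}(b).

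Let $w(X)$ be the sum of the numbers $|c|$ over the labels in $X$, and let $I(X)$ be the number of breaks in $X$. Define $w(Y)$ and $I(Y)$ in the same way. The equality $\|X\|=\|Y^{-1}\|$ gives
$$w(X)=w(Y)\ \text{ at }r_i,\qquad w(X)+I(X)=w(Y)+I(Y)\ \text{ at }r_i' .$$
So $I(X)=I(Y)$. As $i$ varies, every pair of the three cuts occurs. The numbers $I_1,I_2,I_3$ of breaks in the three arcs therefore satisfy
$$I_1=I_2+I_3,\qquad I_2=I_1+I_3,\qquad I_3=I_1+I_2,$$
and all of them are zero.

Thus $f_1,\ldots,f_m$ is a path from $q_0$ to $q_3$. It first follows the original automaton to $q_1$, reading some $u\in\mathcal L$, and after that its labels lie in $B_2\cup B_3$. These labels lie in $\Omega$ at $P$, so \eqref{eq:cycle} gives $\pi(o^{N+1}u)\in\Omega$. By Proposition~\ref{prop:encode}, $N\in E$.
\end{proof}

\begin{Corollary}\label{cor:reductive}
Let $G$ be a reductive group over a number field $k$, not necessarily connected. The Submonoid Membership Problem for $G(k)$ is decidable if and only if $G^\circ$ is a torus. In particular, it is decidable for the multiplicative group of a finite-dimensional division algebra over $\Q$ if and only if the algebra is commutative.
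\end{Corollary}
\begin{proof}
If $G^\circ$ is not a torus, it is not solvable and Theorem~\ref{thm:main} applies. The converse is known, and we recall the argument. The subgroup $G^\circ(k)$ is abelian and has finite index. Fix coset representatives. Rewriting a word over $A$ from left to right gives a finite automaton on the cosets, with outputs in $G^\circ(k)$. By Parikh's theorem, membership reduces to finitely many equations $t_1^{x_1}\cdots t_j^{x_j}=t$ with $x_i\in\N$ and commuting matrices over $k$. These are decidable by \cite{bbcil}.

The multiplicative group of a division algebra is the group of rational points of a connected reductive group, which is a torus exactly when the algebra is commutative.
\end{proof}

\begin{Corollary}\label{cor:arithmetic}
Let $G\le\mathrm{GL}_d$ be as in Theorem~\ref{thm:main}. There are an integer $s$ and a set $\mathcal P$ of primes of positive density such that, for any distinct $p_1,\ldots,p_s\in\mathcal P$, the group $G(\mathcal O_k[1/(p_1\cdots p_s)])$ has a finitely generated submonoid with undecidable membership problem.
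\end{Corollary}
\begin{proof}
Fix an undecidable r.e.\ set $E$. Choose a compact open subgroup $\prod_v\mathcal K_v$ of the finite adelic points of $H$ that $\varphi$ maps to integral matrices. Let $\mathcal P$ consist of the good primes $p>2l+1$ with $\mathcal K_p=\SL_n(\Z_p)$, where $l$ is the number of states above. This excludes only finitely many good primes. For a finite set $T\subset\mathcal P$, let $\Gamma_T$ be the group of elements of $H(K)$ that lie in $\mathcal K_v$ at all finite places $v\notin T$.

The letters and markers were prescribed at a number of primes that depends only on $E$ and $n$, and any primes of $\mathcal P$ can be used. Let $T$ consist of these primes and one more. By (F4), the letters and markers can be chosen in $\Gamma_T$.

In the proof of Theorem~\ref{thm:sat}, take $x\in\mathcal P\setminus T$, and shrink $W$ by requiring its elements to lie in $\mathcal K_v$ at all finite places outside $T\cup\{x\}$. By (F4) we still have $H(\Ad)=H(K)W$. The resulting elements $b_i$ lie in $\Gamma_{T\cup\{x\}}$, so we may take $B$ inside this group. Hence $A,g,h$ lie in it, and their images under $\varphi$ are integral outside the primes of $T\cup\{x\}$. Take $s=|T|+1$.
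\end{proof}

\end{document}
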